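\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\viol}{viol}
\DeclareMathOperator{\sxc}{sxc}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
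\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}

\begin{document}

\title{Moment polytopes of tensors have no small linear or semidefinite descriptions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The moment polytope of a tensor records which quantum marginals can be reached from it and which irreducible representations occur in its powers. It can have exponentially many vertices and facets. So can the Horn polytope, which the hives of Knutson and Tao nevertheless describe by a linear program of polynomial size.

We prove that no such description exists for tensors in general. We construct explicit integer tensors in $\C^n\ot\C^n\ot\C^n$ of rank at most $n$ whose moment polytopes cannot be described, even up to error $n^{-2}$, by a linear or semidefinite program of size less than $2^{n^{1/300}}$. This rules out hive-like rules for the multiplicities of their orbit closures. It also separates tensor scaling, which reaches this precision in polynomial time, from all small semidefinite relaxations. At constant precision, linear programs of polynomial size always exist.

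The proof shows that the base polytope of every matroid representable over $\C$ is a section of the moment polytope of a small tensor. We then construct hard matroids in characteristic zero, replacing the usual parity obstruction by a sum-of-squares lower bound for integer flows.
\end{abstract}

\tableofcontents

\section{Introduction}

Tensors encode bilinear problems in algebraic complexity theory and multipartite states in quantum information. To every tensor $T$ belongs a convex polytope $\Delta(T)$, its \emph{moment polytope} \cite{Nes,Bri}. It appears
\begin{itemize}
\item in quantum information, as the set of marginal spectra reachable from $T$ by local operations \cite{WDGC};
\item in algebraic complexity, as a source of obstructions to degeneration \cite{BI} and as the domain over which the quantum functionals are optimized \cite{CVZ};
\item in optimization, as the set of feasible targets of scaling algorithms \cite{BFG}.
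\end{itemize}

Each of these uses calls for a description of the polytope. Van den Berg, Christandl, Lysikov, Nieuwboer, Walter and Zuiddam \cite{BCL} gave an algorithm that lists its inequalities, and with it determined all moment polytopes in $\C^3\ot\C^3\ot\C^3$. They observe that such lists can be exponentially long, so that they cannot be produced efficiently in general.

A long list does not exclude a short description. Horn's problem has exponentially many essential inequalities, yet with the entries of a hive as auxiliary variables it becomes a linear program of polynomial size \cite{KT}. Similar models exist for moment cones of quivers \cite{CCK,VW}. One could therefore hope that every moment polytope is the projection of a small linear program, or at least of a small semidefinite program. We show that this is false.

\paragraph{New results.}
\begin{itemize}
\item We give explicit tensors whose moment polytopes need semidefinite programs of size $2^{n^{\Omega(1)}}$, even when an inverse polynomial error is allowed (Theorem~\ref{thm:main}).
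\item We deduce that the multiplicities of their orbit closures have no polyhedral model of polynomial size (Corollary~\ref{cor:hives}).
\item We show that moment polytopes of $3$-tensors contain all base polytopes of $\C$-representable matroids as sections (Theorem~\ref{thm:universal}).
\item We prove the corresponding lower bound for explicit matroids representable over $\Q$, and hence for rank-one Brascamp--Lieb polytopes (Theorem~\ref{thm:matroid}).
\end{itemize}

\subsection{Describing moment polytopes}

A \emph{semidefinite lift of size $r$} of a convex set $K$ expresses $K$ as an affine image of an affine section of the cone $\mathbb S^r_+$ of real positive semidefinite $r\times r$ matrices. We write $\sxc(K)$ for the least such $r$. A polytope that is the projection of a system of $r$ linear inequalities has $\sxc\le r$. The coefficients of a lift are arbitrary real numbers, and it need not be efficiently computable. Let $\mathbb B$ denote the unit ball of the $\ell_1$-norm.

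\begin{theorem}[Main theorem]\label{thm:main}
For every sufficiently large $n$ one can construct, in time polynomial in $n$, a tensor $T_n\in\C^n\ot\C^n\ot\C^n$ of rank at most $n$, with entries in $\{-6,\dots,6\}$, such that every convex set $K$ with
\[
\Delta(T_n)\subseteq K\subseteq\Delta(T_n)+n^{-2}\,\mathbb B
\]
satisfies $\sxc(K)\ge 2^{n^{1/300}}$.
\end{theorem}

\paragraph{Scaling algorithms.}
Tensor scaling distinguishes points of $\Delta(T)$ from points at distance more than $\eps$, in randomized time polynomial in the input size and $1/\eps$ \cite{BFG}. By Theorem~\ref{thm:main}, no semidefinite relaxation of polynomial size achieves this precision, even if it is tailored to the tensor. The decay of the error is necessary: for each fixed $\eps$ there is a linear relaxation of polynomial size (Proposition~\ref{prop:upper}).

\paragraph{Representation theory.}
Consider the multiplicity of the irreducible representation $V^*_{\lambda,\mu,\nu}$ in the coordinate ring of the orbit closure of $T$. A \emph{polyhedral model} for $T$ is a rational cone $\mathcal C\subseteq\R^D$ with an integer linear map $L$ to $\R^{3n}$, such that $L(\mathcal C\cap\Z^D)$ is the set of triples $(\lambda,\mu,\nu)$ of positive multiplicity. Any rule that counts the multiplicities by the lattice points in the fibres of $L$, as hives do for Littlewood--Richardson coefficients, is such a model.

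\begin{corollary}[No hives]\label{cor:hives}
Every polyhedral model for $T_n$ has at least $2^{n^{1/300}}$ facets.
\end{corollary}

\subsection{Matroid polytopes as moment polytopes}

The \emph{base polytope} of a matrix is the convex hull of the indicator vectors of its column bases. It is the moment polytope of a torus orbit in a Grassmannian \cite{GGMS}. The moment polytope of a tensor sorts its coordinates, and so it seems to forget which column is which. We show that the labels can be retained.

\begin{theorem}[Universality]\label{thm:universal}
The base polytope of a non-zero complex matrix with $m$ columns is affinely isomorphic to an affine section of $\Delta(T)$, for an explicit tensor $T$ whose three dimensions and rank are at most $m^2+2m$.
\end{theorem}

\begin{theorem}[Hard matroids in characteristic zero]\label{thm:matroid}
For every sufficiently large $m$ one can construct, in time polynomial in $m$, an integer matrix with at most $m$ columns whose base polytope $P$ satisfies $\sxc(P)\ge2^{m^{1/150}}$.
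\end{theorem}

By a theorem of Barthe \cite{Bar}, $P$ is also the Brascamp--Lieb polytope of the columns of the matrix.

\subsection{Techniques and earlier work}

\paragraph{Extension complexity.}
Exponential lower bounds for linear lifts are known for the travelling salesman polytope \cite{FMPTW} and the matching polytope \cite{Rot2}. Lee, Raghavendra and Steurer \cite{LRS} obtained the first superpolynomial bounds for semidefinite lifts of explicit polytopes. Exponential semidefinite bounds were recently proved for matching \cite{OAI} and for constraint satisfaction problems \cite{KL}.

Rothvoss \cite{Rot1} showed by counting that some matroid polytopes need linear lifts of exponential size; see also \cite{BHKL}. Counting cannot help here, because there are only $2^{O(m^3)}$ representable matroids on $m$ elements \cite{Nel}. Regular matroids have lifts of polynomial size \cite{AF}. We know of no earlier superpolynomial bound for the moment polytope of a tensor, or for a matroid representable in characteristic zero.

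\paragraph{The obstruction.}
Following Hrube\v s \cite{Hru} and G\"o\"os, Jain and Watson \cite{GJW}, we realize as a slack the number of violated equations of an unsatisfiable system, minus one. In \cite{GJW} and \cite{OAI} the system is a parity contradiction, and in \cite{OAI} the proof uses that low-degree sums of squares cannot refute it.

Our matroid is defined over the same field as the system, and moment polytopes require characteristic zero. We therefore use conservation of an integer flow. This system is refuted simply by adding up its equations, so the parity argument has no analogue. We show that it is nevertheless hard to certify that at least one \emph{whole} equation fails (Theorem~\ref{thm:sos}).

\paragraph{From lifts to sums of squares.}
The passage from a small lift to a low-degree sum of squares follows the strategy of \cite{LRS}. We use the method of \cite{OAI}: average one coordinate at a time under a variance bound, and control the Frobenius norm of a weighted Gram matrix. The estimate in \cite{OAI} loses a constant factor per coordinate, which we cannot afford, as our degree bound is far below the number of coordinates. We prove a version without this loss by taking matrix square roots (Lemma~\ref{lem:step}).

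\subsection{Outlook}

We have not optimized the exponent $1/300$. The tensors $T_n$ are far from generic, and we prove no lower bound for the Kronecker polytope or for the moment polytopes of the unit and matrix multiplication tensors. Whether these have small lifts remains open. Theorem~\ref{thm:main} shows that a positive answer would have to use their particular structure.

\subsection{Overview of the paper}

Section~\ref{sec:prelim} recalls moment polytopes and lifts. Section~\ref{sec:tensor} proves Theorem~\ref{thm:universal}. Section~\ref{sec:sos} contains the lower bound for integer flows, and Section~\ref{sec:matroid} turns the flow problem into a matroid. In Section~\ref{sec:lift} we convert lifts into sums of squares and prove the remaining results.

\section{Moment polytopes and their lifts}\label{sec:prelim}

In this section we fix notation and collect the standard facts that we use. We also show that small lifts exist at constant precision.

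\subsection{Setting and notation}

Let $A,B,C$ be finite-dimensional complex Hilbert spaces and $\GL=\GL(A)\times\GL(B)\times\GL(C)$. A non-zero $S\in A\ot B\ot C$ has three marginals $\mu_1(S),\mu_2(S),\mu_3(S)$, the one-party partial traces of $SS^*/\|S\|^2$. We write $\spec\mu(S)$ for the concatenation of their spectra, each in non-increasing order. The moment polytope of $T\neq0$ is
\[
\Delta(T)=\bigl\{\spec\mu(S)\ \big|\ S\in\overline{\GL\cdot T}\setminus\{0\}\bigr\}.
\]
It is a convex polytope. It also equals the closure of the set of normalized triples $(\lambda,\mu,\nu)$ of positive multiplicity in the coordinate ring of $\overline{\GL\cdot T}$. See \cite{Nes,Bri} and \cite[Section~2]{BCL}.

\begin{lemma}[Valid inequalities]\label{lem:valid}
Let $h=(h^1\mid h^2\mid h^3)$ consist of three non-increasing real vectors. Suppose that, in some bases of $A,B,C$, we have $h^1_i+h^2_j+h^3_k\ge0$ whenever $T_{ijk}\ne0$. Then $\langle h,p\rangle\ge0$ for all $p\in\Delta(T)$.
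\end{lemma}
\begin{proof}
Every unit vector $S\in\GL\cdot T$ satisfies the hypothesis in suitable bases. Apply Gram--Schmidt to these bases. Each old basis vector is a combination of new ones of smaller or equal index, so the hypothesis holds in orthonormal bases. In those bases,
\[
0\le\sum_{i,j,k}|S_{ijk}|^2(h^1_i+h^2_j+h^3_k)=\sum_{\ell=1}^3\langle h^\ell,\diag\mu_\ell(S)\rangle\le\langle h,\spec\mu(S)\rangle,
\]
because the spectrum of a Hermitian matrix majorizes its diagonal. The claim follows by continuity.
\end{proof}

A function on a product of finite sets, with values in a Euclidean space, has \emph{degree at most $d$} if it is a sum of functions that each depend on at most $d$ coordinates. Expectations are over uniform distributions unless stated otherwise. The norm $\|\cdot\|$ of a matrix is its Frobenius norm.

\subsection{Semidefinite lifts}

The next lemma combines the factorization theorem \cite{GPT} with a rescaling as in \cite{BDP}.

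\begin{lemma}[Factorization]\label{lem:factor}
Let $K$ have a semidefinite lift of size $r-1$. Let $(p_a)$ be finitely many points of $K$, and let $(\ell_b)$ be affine functions that are non-negative on $K$, with $\ell_b(p_a)\le\beta$ for all $a,b$. Then there are positive semidefinite matrices $P_a,Q_b$ of a common size with
\[
\ell_b(p_a)=\Tr(P_aQ_b),\qquad \Tr P_a\le r,\qquad \Tr Q_b\le\beta .
\]
\end{lemma}
\begin{proof}
Write $K=f(\mathcal L\cap\mathbb S_+^{r-1})$ with $f$ affine. After passing to a face of the cone, $\mathcal L$ contains a positive definite matrix. Semidefinite duality gives $\ell_b(f(X))=\Tr(XQ_b')+c_b$ on $\mathcal L$, with $Q'_b\succeq0$ and $c_b\ge0$. Choose a feasible preimage $X_a$ of $p_a$, and put $P_a=X_a\oplus1$ and $Q_b=Q'_b\oplus c_b$.

Compress all matrices to the range of $\sum_aP_a$, and let $\overline P$ be a convex combination of the $P_a$ of maximal determinant. Replace $P_a$ by $\overline P^{-1/2}P_a\overline P^{-1/2}$ and $Q_b$ by $\overline P^{1/2}Q_b\overline P^{1/2}$, so that $\overline P=I$. Then $\Tr Q_b=\Tr(\overline PQ_b)\le\beta$. The derivative of $\log\det$ at $I$ in the direction $P_a-I$ is non-positive, so $\Tr P_a\le\Tr I\le r$.
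\end{proof}

\subsection{Small lifts at constant precision}

The following uses Birg\'e's approximation of monotone distributions \cite{Bir}. It is not needed later.

\begin{proposition}\label{prop:upper}
For every non-zero $T\in\C^n\ot\C^n\ot\C^n$ and $0<\eps\le1$ there is a polytope $K$ with $\Delta(T)\subseteq K\subseteq\Delta(T)+\eps\mathbb B$ that is the projection of a system of $(2n/\eps)^{O(1/\eps)}$ linear inequalities.
\end{proposition}
\begin{proof}
Let $\delta=\eps/24$ and let $p$ be a non-increasing probability vector. Shrink each level set $\{i\mid p_i\ge t\}$ to the largest initial segment it contains whose length is of the form $\lceil(1+\delta)^j\rceil$. This loses mass at most $\delta$. Then round each entry down to $0$ or to a power of $1+\delta$ that is at least $\delta/n$. This loses at most $3\delta$.

The result is a monotone staircase with $O(\delta^{-1}\log(n/\delta))$ possible positions and heights, so there are $(n/\delta)^{O(1/\delta)}$ outcomes. Two points of $\Delta(T)$ with the same three outcomes are at distance at most $24\delta$. Choose one point for each triple of outcomes that occurs, and let $K$ be their convex hull plus $\eps\mathbb B$.
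\end{proof}

\section{Matroid polytopes are sections of moment polytopes}\label{sec:tensor}

In this section we prove Theorem~\ref{thm:universal}. Let $v_1,\dots,v_m$ span $\C^\rho$, let $\rk$ be their rank function, and let $P\subseteq\R^m$ be their base polytope. Write $y(F)=\sum_{i\in F}y_i$. By Edmonds' theorem \cite{Edm},
\begin{equation}\label{eq:edmonds}
P=\{y\in\R^m\mid y([m])=\rho,\ \ y(F)\le\rk F\text{ for all }F\subseteq[m]\}.
\end{equation}

We start from $\sum_iv_i\ot f_i\ot g_i$ and attach to $f_i$ and $g_i$ maximally entangled pairs of different sizes. These fix the positions of $f_i$ and $g_i$ in the sorted spectra. Put $i^*=m+1-i$ and
\[
A=\C^\rho\oplus\bigoplus_{i=1}^m(A_i\oplus A_i'),\qquad
B=\bigoplus_{i=1}^m(\C f_i\oplus B_i),\qquad
C=\bigoplus_{i=1}^m(\C g_i\oplus C_i).
\]
Here $A_i$ and $C_i$ have dimension $i$, with bases $a_{ij}$ and $c_{ij}$, and $A'_i$ and $B_i$ have dimension $i^*$, with bases $a'_{ij}$ and $b_{ij}$. We take all named basis vectors, together with the standard basis of $\C^\rho$, to be orthonormal. Define
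\begin{equation}\label{eq:tensor}
T=\sum_{i=1}^m\Bigl(v_i\ot f_i\ot g_i+\sum_{j=1}^{i}a_{ij}\ot f_i\ot c_{ij}+\sum_{j=1}^{i^*}a'_{ij}\ot b_{ij}\ot g_i\Bigr).
\end{equation}
There are $m^2+2m$ terms, and all three dimensions are at most $m^2+2m$. We order the summands of the three spaces as
\[
A_1,A'_m,A_2,A'_{m-1},\dots,A_m,A'_1,\C^\rho;\qquad
f_m,\dots,f_1,B_m,\dots,B_1;\qquad
g_1,\dots,g_m,C_1,\dots,C_m .
\]

Let $Z=\rho+m(m+3)$. For $y\in\R^m$ and $F\subseteq[m]$ we define vectors $\iota(y)$ and $h_F$ by giving their entries on each summand. Here $\epsilon_i=0$ if $i\in F$ and $\epsilon_i=1$ otherwise.
\begin{center}
\begin{tabular}{lll}\toprule
Summand & $Z\,\iota(y)$ & $h_F$\\\midrule
$A_i$ & $1+1/i$ & $m$\\
$A'_i$ & $1+1/i^*$ & $m$\\
$\C^\rho$ & $1$ & $0$ on the first $\rk F$ coordinates, $-1$ on the others\\
$f_i$ & $i+1+y_i$ & $i+\epsilon_i$\\
$B_i$ & $1+1/i^*$ & $i-m$\\
$g_i$ & $i^*+1+y_i$ & $-i$\\
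$C_i$ & $1+1/i$ & $-m-i-\epsilon_i$\\\bottomrule
\end{tabular}
\end{center}
In the chosen order, all three parts of $h_F$ are non-increasing, and so are those of $\iota(y)$ for $y\in[0,1]^m$. Also $\|h_F\|_\infty\le2m+1$.

\begin{proposition}\label{prop:section}
We have $\iota(P)\subseteq\Delta(T)$. For every $F\subseteq[m]$, the inequality $\langle h_F,p\rangle\ge0$ holds on $\Delta(T)$, and
\begin{equation}\label{eq:slack}
Z\,\langle h_F,\iota(y)\rangle=\rk F-y(F)\qquad\text{whenever }y([m])=\rho .
\end{equation}
\end{proposition}
\begin{proof}
Let $J\subseteq[m]$ index a basis, and map $(v_i)_{i\in J}$ to the standard basis of $\C^\rho$. For $i\notin J$, scale $f_i$ by $t$ and $C_i$ by $1/t$, and let $t\to0$. This removes the terms $v_i\ot f_i\ot g_i$ with $i\notin J$ and leaves the others unchanged. Finally scale $A_i$ by $\sqrt{1+1/i}$ and $A'_i$ by $\sqrt{1+1/i^*}$.

Any two terms of the resulting tensor differ in at least two factors, so its marginals are diagonal. Their entries are those of $\iota(\mathbf 1_J)$. Convexity of $\Delta(T)$ gives $\iota(P)\subseteq\Delta(T)$.

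Now choose a basis of $\C^\rho$ whose first $\rk F$ vectors span $\{v_i\mid i\in F\}$. The terms in the two inner sums of \eqref{eq:tensor} have $h_F$-weight zero. Every component of $v_i$ has weight at least $-\epsilon_i$, and $f_i\ot g_i$ has weight $\epsilon_i$. So Lemma~\ref{lem:valid} applies.

In $Z\langle h_F,\iota(y)\rangle$, the masses coming from the inner sums contribute zero. What remains is $-(\rho-\rk F)+\sum_i\epsilon_iy_i$, which gives \eqref{eq:slack}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
The map $\iota$ is affine and injective. If $\iota(y)\in\Delta(T)$, then its second part sums to one, so $y([m])=\rho$. Then \eqref{eq:slack} and \eqref{eq:edmonds} give $y\in P$. Hence $\iota(P)=\Delta(T)\cap\iota(\R^m)$.
\end{proof}

\section{A sum-of-squares lower bound for integer flows}\label{sec:sos}

In this section we define an infeasible flow problem on a grid. We prove that its number of violated equations, minus one, is far from every sum of squares of low degree.

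\subsection{The flow problem}

Fix $N\ge4$. We take $9N+1$ \emph{sources} of size $1$, $N$ sources of size $3$, and $6N$ \emph{sinks} of size $2$. Sources and sinks are called \emph{units}. The total supply exceeds the total demand by one.

Number the sources $1,\dots,n_1$ and the sinks $1,\dots,n_2$. The graph $(V,E)$ has the vertices $(i,j)\neq(0,0)$ with $0\le i\le n_1$ and $0\le j\le n_2$. For all $i,j\ge1$ it has a \emph{row edge} joining $(i,j-1)$ to $(i,j)$ and a \emph{column edge} joining $(i,j)$ to $(i-1,j)$. It has maximum degree $4$, and $|V|,|E|=O(N^2)$. The parity of $i+j$ gives a bipartition $V=V_0\sqcup V_1$.

The \emph{charge} $c_v$ is the size of source $i$ for $v=(i,0)$, is $-2$ for $v=(0,j)$, and is $0$ otherwise. Thus $\sum_vc_v=1$. We view $z\in\Z^E$ as a flow from $V_0$ to $V_1$, and write $E(v)$ for the set of edges at $v$. The equation at $v$ says that the net outflow equals the charge:
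\begin{equation}\label{eq:conserve}
\sum_{e\in E(v)}z_e=c_v\quad(v\in V_0),\qquad -\sum_{e\in E(v)}z_e=c_v\quad(v\in V_1).
\end{equation}
Let $\viol(z)$ be the number of violated equations. Their sum reads $0=1$, so $\viol(z)\ge1$.

\begin{theorem}\label{thm:sos}
Let $\varphi$ be a function of degree at most $d$ from $\{-3,\dots,3\}^E$ to a Euclidean space, such that
\[
\Bigl|\,\|\varphi(z)\|-\sqrt{\viol(z)-1}\,\Bigr|\le\tfrac1{100}\qquad\text{for all }z .
\]
Then $d^4>N/2^{22}$.
\end{theorem}

The idea is that a function of low degree must give each violation a contribution of its own, almost independently of the other violations. An unserved source of size $1$ can be the only violation, so it contributes nothing. An unserved sink can occur together with just one other violation, so it contributes at most $1$. But adding one unserved sink and two unserved sources of size $1$ has to increase $\|\varphi\|^2$ by $3$.

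\subsection{Transport plans}

A \emph{plan} is a bipartite multigraph $\pi$ between sources and sinks in which every connected component is one of the following:
\begin{itemize}
\item a single unit, which we call \emph{idle};
\item a $\mathsf Y$-component: a sink joined to two sources of size $1$;
\item a $\mathsf Z$-component: a source of size $3$, joined by two edges to one sink and by one edge to a second sink, which is also joined to a source of size $1$.
\end{itemize}
The degree of a unit that is not idle equals its size.

The \emph{type} of $\pi$ is $s=(s_1,s_2,s_3)$, where $s_\kappa$ counts the idle units of size $\kappa$. We put $|s|=s_1+s_2+s_3$. A plan of type $s$ has $N-s_3$ components of kind $\mathsf Z$ and $4N-s_2+2s_3$ of kind $\mathsf Y$. Deleting the edges of a component adds to the type the vector
\[
\mathsf Y=(2,1,0)\qquad\text{or}\qquad\mathsf Z=(1,2,1).
\]

Let $\pi_{ij}$ be the number of edges between source $i$ and sink $j$. Send $\sum_{j'\ge j}\pi_{ij'}$ from $(i,j-1)$ to $(i,j)$, and send $\sum_{i'\ge i}\pi_{i'j}$ from $(i,j)$ to $(i-1,j)$. This defines a flow $z(\pi)\in\{-3,\dots,3\}^E$. It violates exactly the equations at the boundary vertices of idle units, so $\viol(z(\pi))=|s|$. We write $\varphi(\pi)$ for $\varphi(z(\pi))$. Note that $\|\varphi(\pi)\|^2\le2|s|$.

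Each coordinate of $z(\pi)$ is determined by the edges of $\pi$ at a single unit. Call a family of plans $(\pi_x)_{x\in\{0,1\}^t}$ \emph{local} if, for each unit, the edges at that unit depend on at most one bit of $x$. For a local family, $x\mapsto\varphi(\pi_x)$ has degree at most $d$.

\begin{definition}[Sensitivity]
For $\kappa\in\{1,2\}$, a \emph{$\kappa$-marked plan} is a triple $(\pi,u,u')$, where $u$ is an idle unit of size $\kappa$ and $u'$ is a unit of size $\kappa$ in a $\mathsf Y$-component. Let $\pi^{uu'}$ be the plan obtained by exchanging $u$ and $u'$. It has the same type as $\pi$. We define
\[
\sigma_\kappa(s)=\E\,\|\varphi(\pi)-\varphi(\pi^{uu'})\|^2,
\]
where the expectation is over the $\kappa$-marked plans of type $s$.
\end{definition}

The group $\mathfrak S$ of size-preserving permutations of the units acts transitively on the $\kappa$-marked plans of a given type. Hence every $\mathfrak S$-invariant distribution on them is uniform.

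\subsection{Proof of the lower bound}

Our one analytic tool is Markov's inequality for polynomials, used as in \cite{NS}.

\begin{lemma}\label{lem:markov}
If a vector-valued function $g$ on $\{0,1\}^t$ has degree at most $D$ and $\|g\|\le\beta$ everywhere, then $\bigl\|\sum_{j=1}^t(g(e_j)-g(0))\bigr\|\le2D^2\beta$.
\end{lemma}
\begin{proof}
Taking the inner product with a unit vector, we may assume $g$ is real. The expectation of $g$ on independent bits of bias $p$ is a polynomial in $p$ of degree at most $D$, bounded by $\beta$ on $[0,1]$. The sum in question is its derivative at $0$. Markov's inequality bounds this by $2D^2\beta$.
\end{proof}

\begin{lemma}[Sensitivities are bounded]\label{lem:bounded}
If $s_\kappa\ge1$ and plans of type $s$ have at least $s_\kappa$ components of kind $\mathsf Y$, then $\sigma_\kappa(s)\le64d^2|s|/s_\kappa$.
\end{lemma}
\begin{proof}
Choose a random plan $\pi$ of type $s$ and a random ordering $u_1,\dots,u_{s_\kappa}$ of its idle units of size $\kappa$. Choose at random distinct $\mathsf Y$-components, one for each $j$, and a unit $u'_j$ of size $\kappa$ in the $j$-th. Let $\pi_x$ arise by exchanging $u_j$ and $u'_j$ whenever $x_j=1$. This family is local.

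Hence $g(x)=\|\varphi(\pi_x)-\varphi(\pi)\|^2$ has degree at most $2d$, with $g(0)=0$ and $0\le g\le8|s|$. Lemma~\ref{lem:markov} gives $\sum_jg(e_j)\le64d^2|s|$. Each $g(e_j)$ has expectation $\sigma_\kappa(s)$.
\end{proof}

\begin{lemma}[Sensitivities are stable]\label{lem:stable}
We have $|\sigma_\kappa(s+X)-\sigma_\kappa(s)|\le2560\,d^4/N$ for each of the following choices of $(\kappa,s,X)$:
\[
(1,(1,0,0),\mathsf Y),\qquad(2,(0,1,1),\mathsf Y),\qquad(2,(2,2,1),\mathsf Y),\qquad(2,(3,1,0),\mathsf Z).
\]
\end{lemma}
\begin{proof}
Choose a random $\kappa$-marked plan $(\pi,u,u')$ of type $s$. Choose a random ordered list of $N$ distinct components of kind $X$ not containing $u'$. In each of the four cases there are enough of them. For $x\in\{0,1\}^N$, let $\pi_x$ arise by deleting the edges of the $j$-th component whenever $x_j=1$. Both $(\pi_x)$ and $(\pi_x^{uu'})$ are local families. Therefore
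\[
g(x)=\E\,\|\varphi(\pi_x)-\varphi(\pi_x^{uu'})\|^2
\]
has degree at most $2d$. The distribution of $(\pi_x,u,u')$ is $\mathfrak S$-invariant, so $g(x)=\sigma_\kappa(s+jX)$, where $j$ is the number of ones in $x$.

The type $s'=s+jX$ satisfies $|s'|\le5+4j$ and $1+j\le s'_\kappa\le2N+3$. Its plans have at least $3N-1\ge2N+3$ components of kind $\mathsf Y$. So Lemma~\ref{lem:bounded} gives $0\le g\le320d^2$. By Lemma~\ref{lem:markov},
\[
N\,|\sigma_\kappa(s+X)-\sigma_\kappa(s)|\le8d^2\cdot320d^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sos}]
Suppose that $d^4\le N/2^{22}$. Then the bound in Lemma~\ref{lem:stable} is less than $0.001$.

On plans of type $(1,0,0)$ we have $\|\varphi\|\le0.01$, so $\sigma_1(1,0,0)\le0.0004$. On plans of type $(0,1,1)$ we have $\|\varphi\|\le1.01$, so $\sigma_2(0,1,1)\le4.0804$. Observe that
\[
(1,0,0)+\mathsf Y=(3,1,0),\qquad (0,1,1)+\mathsf Y=(2,2,1),\qquad(2,2,1)+\mathsf Y=(3,1,0)+\mathsf Z .
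\]
Thus Lemma~\ref{lem:stable} gives
\begin{equation}\label{eq:sigmas}
\sigma_1(3,1,0)\le0.0014,\qquad\sigma_2(3,1,0)\le4.0834 .
\end{equation}

Let $\pi$ be a plan of type $(1,0,0)$. It has $4N$ components of kind $\mathsf Y$. Let $\pi_j$ be the plan of type $(3,1,0)$ obtained by deleting the edges of the $j$-th. Deleting arbitrary sets of these components gives a local family on which $\|\varphi\|^2\le2(1+12N)\le25N$. By Lemma~\ref{lem:markov},
\[
\|\E_j\,\varphi(\pi_j)\|\le0.01+\frac{10d^2\sqrt N}{4N}<0.012 .
\]
Also $\|\varphi(\pi_j)\|\ge\sqrt3-0.01>1.72$. Comparing with independent $j$ and $j'$, we get
\begin{equation}\label{eq:far}
\E_{j\ne j'}\|\varphi(\pi_j)-\varphi(\pi_{j'})\|^2\ge2\,\E_j\|\varphi(\pi_j)\|^2-2\,\|\E_j\,\varphi(\pi_j)\|^2>2.4^2 .
\end{equation}

Now choose $\pi$ and $j\neq j'$ at random, and order the two sources in each of the two components at random. We can pass from $\pi_j$ to $\pi_{j'}$ by three exchanges: first the two sinks, then the two first sources, then the two second sources. Each step exchanges an idle unit with a unit in a $\mathsf Y$-component of a plan of type $(3,1,0)$. The marked plan at each step has an $\mathfrak S$-invariant distribution, so it is uniform. By Minkowski's inequality and \eqref{eq:sigmas},
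\[
\bigl(\E\,\|\varphi(\pi_j)-\varphi(\pi_{j'})\|^2\bigr)^{1/2}\le\sqrt{\sigma_2(3,1,0)}+2\sqrt{\sigma_1(3,1,0)}<2.1 .
\]
This contradicts \eqref{eq:far}.
\end{proof}

\section{A matroid over the rationals from integer flows}\label{sec:matroid}

In this section we construct an integer matrix whose base polytope has $\viol(z)-1$ among its slacks. The flow on each edge is split between a basis and an inequality, in such a way that neither reveals it.

\subsection{Quadrics and their tangents}

Let $\F=\F_{13}$, whose elements we represent by the integers $-6,\dots,6$. Let $k$ be minimal with $13^k\ge8\cdot13^2|E|^2$, so that
\begin{equation}\label{eq:theta}
13^k=O(N^4),\qquad\theta:=\sqrt{2\cdot13^{-k}}\le\frac1{2\cdot13\,|E|}.
\end{equation}
Let $\cA=\F^k\times\F^k$. Let $\cB$ be the set of polynomials $b(u)=u^{\mathsf T}Mu+2\eta^{\mathsf T}u+\gamma$ on $\F^k$ with $M$ symmetric.

We say that $a=(u,\xi)\in\cA$ is \emph{tangent} to $b$ if $\xi=Mu+\eta$. We then write $b(a)$ for the integer representing $b(u)$. We say that $a$ \emph{fits} $b$ if moreover $|b(a)|\le3$. For $a=(u,\xi)$ and $a'=(u',\xi')$, let $\omega(a,a')$ be the integer representing $(u-u')^{\mathsf T}(\xi+\xi')$. Clearly $\omega(a,a)=0$.

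\begin{lemma}[Trapezoid rule]\label{lem:trapezoid}
If $a$ and $a'$ fit $b$, then $\omega(a,a')=b(a)-b(a')$ in $\Z$.
\end{lemma}
\begin{proof}
In $\F$ we have $(u-u')^{\mathsf T}(M(u+u')+2\eta)=b(u)-b(u')$, since $M$ is symmetric. So the two integers are congruent modulo $13$, and both lie in $[-6,6]$.
\end{proof}

For $a\in\cA$ and $z\in\F$, let $\nu_{a,z}$ be the uniform distribution on the $b\in\cB$ to which $a$ is tangent and for which $b(a)=z$.

\begin{lemma}[Mixing]\label{lem:mixing}
The average of $\nu_{a,z}$ over $(a,z)$ is uniform on $\cB$. For every $g\colon\cB\to\R$,
\[
\E_{a,z}\bigl(\E_{b\sim\nu_{a,z}}g(b)-\E g\bigr)^2\le\theta^2\,\E(g-\E g)^2 .
\]
\end{lemma}
\begin{proof}
Write $b(u)=\hat u^{\mathsf T}\Psi\hat u$, where $\hat u=(1,u)$ and $\Psi$ is a symmetric matrix of size $k+1$. The conditions defining $\nu_{a,z}$ say that $\Psi\hat u=(z-u^{\mathsf T}\xi,\ \xi)$. So for fixed $u$ the $\nu_{a,z}$ are the uniform distributions on the fibres of the surjective linear map $\Psi\mapsto\Psi\hat u$. This proves the first claim.

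The characters of $\cB$ are $\Psi\mapsto\exp(2\pi i\Tr(H\Psi)/13)$ with $H$ symmetric. Averaging over the fibres keeps the characters with $H=w\hat u^{\mathsf T}+\hat uw^{\mathsf T}$ for some $w$, and annihilates the others. For such $H$, the linear form $\hat u^{\mathsf T}x$ divides the quadratic form $x^{\mathsf T}Hx$. A non-zero quadratic form has at most two linear factors up to scaling. Hence each non-trivial character is kept for at most two of the $13^k$ values of $u$. Parseval's identity gives the second claim.
\end{proof}

\subsection{The matroid}

We define an integer matrix $W$ with row set $\mathcal R$ and column set $\mathcal K$.
\begin{itemize}
\item The rows are the pairs $(v,x)$ with $v\in V_0$ and $x\in\cA^{E(v)}$, the vertices $w'\in V_1$, and a symbol $*$.
\item The columns are the vertices $v'\in V_0$, the pairs $(w,y)$ with $w\in V_1$ and $y\in\cA^{E(w)}$, and a symbol $*$.
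\end{itemize}
The entries are as follows.
\begin{center}
\begin{tabular}{c|ccc}
 & $v'$ & $(w,y)$ & $*$\\\hline
$(v,x)$ & $\delta_{vv'}$ & $\omega(x_e,y_e)$ if $e=vw\in E$, otherwise $0$ & $0$\\
$w'$ & $0$ & $\delta_{ww'}$ & $1$\\
$*$ & $1$ & $0$ & $-1$
\end{tabular}
\end{center}
Our matroid consists of the columns of $[\,I\mid W\,]$, indexed by $\mathcal R\sqcup\mathcal K$. Its entries lie in $\{-6,\dots,6\}$. By \eqref{eq:theta} it has
\[
m_N=O(|V|\,|\cA|^4)=O(N^{34})
\]
elements. For $R\subseteq\mathcal R$ and $K\subseteq\mathcal K$, its rank function satisfies
\begin{equation}\label{eq:rank}
\rk\bigl((\mathcal R\setminus R)\cup K\bigr)=|\mathcal R\setminus R|+\operatorname{rank}W[R,K].
\end{equation}

Let $\bb=(b_e)\in\cB^E$. We call $(v,x)$, with $v\in V$ and $x\in\cA^{E(v)}$, \emph{admissible} for $\bb$ if each $x_e$ fits $b_e$ and the integers $z_e=b_e(x_e)$ satisfy equation \eqref{eq:conserve} at $v$. For $\ba\in\cA^E$ we put
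\[
S(\ba,\bb)=\#\bigl\{v\in V\ \big|\ (v,\ba|_{E(v)})\text{ is not admissible for }\bb\bigr\}-1 .
\]
If $z\in\{-3,\dots,3\}^E$ and each $b_e$ lies in the support of $\nu_{a_e,z_e}$, then
\begin{equation}\label{eq:Sviol}
S(\ba,\bb)=\viol(z)-1 .
\end{equation}

\begin{proposition}\label{prop:matroid}
There are bases $J_\ba$ for $\ba\in\cA^E$, and sets $F_\bb$ and integers $\tau_\bb\ge\rk F_\bb$ for $\bb\in\cB^E$, such that $\tau_\bb-|J_\ba\cap F_\bb|=S(\ba,\bb)$ for all $\ba$ and $\bb$.
\end{proposition}
\begin{proof}
Let $R_\ba$ consist of the rows $(v,\ba|_{E(v)})$ for $v\in V_0$, all $w'\in V_1$, and $*$. Define $K_\ba$ in the same way. Both have $|V|+1$ elements. Since $\omega(a_e,a_e)=0$,
\[
W[R_\ba,K_\ba]=\begin{pmatrix}I&0&0\\0&I&\mathbf 1\\\mathbf 1^{\mathsf T}&0&-1\end{pmatrix},
\]
which has determinant $-1$. By \eqref{eq:rank}, $J_\ba=(\mathcal R\setminus R_\ba)\cup K_\ba$ is a basis.

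Let $R_\bb$ and $K_\bb$ be obtained from $\mathcal R$ and $\mathcal K$ by removing the pairs that are not admissible for $\bb$. Let $(\mathsf e_v)_{v\in V}$ be the standard basis of $\Q^V$. We assign vectors to the remaining rows (left) and columns (right):
\begin{align*}
(v,x)&\mapsto\mathsf e_v+\sum_{e=vw}b_e(x_e)\,\mathsf e_w, & v'&\mapsto\mathsf e_{v'},\\
w'&\mapsto\mathsf e_{w'}, & (w,y)&\mapsto\mathsf e_w-\sum_{e=vw}b_e(y_e)\,\mathsf e_v,\\
*&\mapsto\sum_{v\in V_0}\mathsf e_v-\sum_{w\in V_1}c_w\mathsf e_w, & *&\mapsto\sum_{w\in V_1}\mathsf e_w-\sum_{v\in V_0}c_v\mathsf e_v .
\end{align*}
Their inner products are the entries of $W[R_\bb,K_\bb]$. For $(v,x)$ and $(w,y)$ this is Lemma~\ref{lem:trapezoid}. For a pair and $*$ it is equation \eqref{eq:conserve}. For $*$ and $*$ it is $\sum_vc_v=1$. The other cases are immediate.

Hence $\operatorname{rank}W[R_\bb,K_\bb]\le|V|$. By \eqref{eq:rank}, the set $F_\bb=(\mathcal R\setminus R_\bb)\cup K_\bb$ has rank at most $\tau_\bb=|\mathcal R\setminus R_\bb|+|V|$. Finally,
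\[
|J_\ba\cap F_\bb|=|\mathcal R\setminus R_\bb|-|R_\ba\setminus R_\bb|+(|V|+1)-|K_\ba\setminus K_\bb| .
\]
Therefore $\tau_\bb-|J_\ba\cap F_\bb|=|R_\ba\setminus R_\bb|+|K_\ba\setminus K_\bb|-1=S(\ba,\bb)$.
\end{proof}

\section{From semidefinite lifts to sums of squares}\label{sec:lift}

In this section we show that a factorization with small traces yields a sum of squares of low degree. We then prove the main theorems.

\subsection{Averaging one edge at a time}

Let $\chi_0=1,\chi_1,\dots,\chi_{12}$ be an orthonormal basis of the real functions on $\F$, with respect to the uniform distribution. Then $\sum_{j\ge1}\chi_j(z)^2=12$ for every $z$. Put
\[
x(z)=\bigl(1,\sqrt\theta\,\chi_1(z),\dots,\sqrt\theta\,\chi_{12}(z)\bigr)^{\mathsf T}\in\R^{13}.
\]

\begin{lemma}[One edge]\label{lem:step}
For every $Q\colon\cB\to\mathbb S^s_+$ there is $G\colon\cA\to\mathbb S_+^{13s}$ such that
\[
\E_{b\sim\nu_{a,z}}Q(b)=(x(z)\ot I_s)^{\mathsf T}\,G(a)\,(x(z)\ot I_s)\quad\text{for all }a,z,
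\]
and $\E_a\|G(a)\|^2\le\E_b\|Q(b)\|^2$.
\end{lemma}
\begin{proof}
Write $Q_{a,z}$ for the left-hand side, $Q_a=\E_zQ_{a,z}$ and $\overline Q=\E_bQ(b)$. Fix $a$ and expand
\[
R(z):=Q_{a,z}^{1/2}=\sum_j\chi_j(z)R_j
\]
with symmetric coefficients $R_j$. Let $\Lambda=[\,R_0\mid\theta^{-1/2}R_1\mid\dots\mid\theta^{-1/2}R_{12}\,]$ and $G(a)=\Lambda^{\mathsf T}\Lambda$. The first claim holds because $\Lambda(x(z)\ot I_s)=R(z)$.

Put $D=\sum_{j\ge1}R_j^2$. Since $Q_a=R_0^2+D$, we have $0\preceq D\preceq Q_a$ and $\Lambda\Lambda^{\mathsf T}=Q_a+(\theta^{-1}-1)D$. Using $\Tr D^2\le\Tr(Q_aD)$, we obtain
\begin{equation}\label{eq:G}
\|G(a)\|^2=\|\Lambda\Lambda^{\mathsf T}\|^2\le\|Q_a\|^2+(\theta^{-2}-1)\Tr(Q_aD).
\end{equation}

Let $Y=Q_a^{1/2}$. Then $\E_z(R(z)-Y)^2=D+(R_0-Y)^2\succeq D$, and so
\[
\Tr(Q_aD)\le\E_z\|(R(z)-Y)Y\|^2\le\E_z\|R(z)^2-Y^2\|^2=\E_z\|Q_{a,z}-Q_a\|^2 .
\]
For the second inequality, take orthonormal eigenvectors $e_i$ of $R(z)$ and $f_j$ of $Y$, with eigenvalues $r_i,y_j\ge0$. In these bases the two matrices have entries $(r_i-y_j)y_j\langle e_i,f_j\rangle$ and $(r_i-y_j)(r_i+y_j)\langle e_i,f_j\rangle$.

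We insert this in \eqref{eq:G} and average over $a$. Since $\E_aQ_a=\overline Q$ and $\theta\le1$,
\begin{align*}
\E_a\|G(a)\|^2&\le\|\overline Q\|^2+\E_a\|Q_a-\overline Q\|^2+(\theta^{-2}-1)\,\E_{a,z}\|Q_{a,z}-Q_a\|^2\\
&\le\|\overline Q\|^2+\theta^{-2}\,\E_{a,z}\|Q_{a,z}-\overline Q\|^2 .
\end{align*}
By Lemma~\ref{lem:mixing}, applied to each entry, this is at most $\|\overline Q\|^2+\E_b\|Q(b)-\overline Q\|^2=\E_b\|Q(b)\|^2$.
\end{proof}

\begin{proposition}\label{prop:lift}
Let $P_\ba$ and $Q_\bb$, for $\ba\in\cA^E$ and $\bb\in\cB^E$, be positive semidefinite with $\Tr P_\ba\le r$ and $\Tr Q_\bb\le\beta$. For $z\in\F^E$ let
\[
\Phi(z)=\E_\ba\,\E_{\bb\sim\bigotimes_e\nu_{a_e,z_e}}\Tr(P_\ba Q_\bb).
\]
Then for every $d$ there is a vector-valued function $\varphi$ of degree at most $d$ such that $\bigl|\,\|\varphi(z)\|-\sqrt{\Phi(z)}\,\bigr|\le\sqrt{r\beta2^{-d}}$ for all $z$.
\end{proposition}
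\begin{proof}
Number the edges $1,\dots,t$ and put $X_j=x(z_j)\ot\dots\ot x(z_1)\ot I$. We construct positive semidefinite matrices $G_j$, depending on $a_1,\dots,a_j$ and $b_{j+1},\dots,b_t$, with the following properties.
\begin{itemize}
\item Averaging $Q_\bb$ over $b_i\sim\nu_{a_i,z_i}$ for all $i\le j$ gives $X_j^{\mathsf T}G_jX_j$.
\item We have $\E\|G_j\|^2\le\beta^2$, where all arguments of $G_j$ are uniform.
\end{itemize}
Take $G_0=Q_\bb$. To obtain $G_{j+1}$, apply Lemma~\ref{lem:step} to $b_{j+1}\mapsto G_j$ for each value of the other arguments. Both properties are preserved.

Write $G(\ba)=G_t$ and $X_t=\zeta(z)\ot I$, where $\zeta(z)=x(z_t)\ot\dots\ot x(z_1)$. Then $\Phi(z)$ is the squared norm of the vector
\[
\widetilde\varphi(z)=\Bigl(|\cA|^{-t/2}\,G(\ba)^{1/2}\,(\zeta(z)\ot I)\,P_\ba^{1/2}\Bigr)_{\ba\in\cA^E}.
\]
Each entry of $\zeta(z)$ is a product of factors $\sqrt\theta\chi_j(z_e)$ with $j\geq1$. Define $\varphi$ in the same way as $\widetilde\varphi$, but with the entries that have more than $d$ such factors set to zero. Then $\varphi$ has degree at most $d$. By \eqref{eq:theta}, the discarded part of $\zeta(z)$ has squared norm
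\[
\sum_{j>d}\binom tj(12\theta)^j\le\sum_{j>d}2^{-j}=2^{-d}.
\]
The operator norm is at most the Frobenius norm, so
\[
\|\widetilde\varphi(z)-\varphi(z)\|^2\le2^{-d}\,\E_\ba\bigl[\|G(\ba)\|\Tr P_\ba\bigr]\le r\beta2^{-d}.\qedhere
\]
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proposition}\label{prop:key}
Let $K$ be a convex set. Suppose there are points $p_\ba\in K$ and affine functions $\ell_\bb$, non-negative on $K$, with $\ell_\bb(p_\ba)=S(\ba,\bb)+10^{-5}$ for all $\ba,\bb$. Then $\sxc(K)\ge2^{\Omega(N^{1/4})}$ as $N\to\infty$.
\end{proposition}
\begin{proof}
Let $K$ have a lift of size $r-1$, and let $d=\lfloor(N/2^{22})^{1/4}\rfloor$. Apply Lemma~\ref{lem:factor} with $\beta=|V|$, and then Proposition~\ref{prop:lift}. By \eqref{eq:Sviol}, we have $\Phi(z)=\viol(z)-1+10^{-5}$ for $z\in\{-3,\dots,3\}^E$.

If $r|V|2^{-d}\le10^{-5}$, then on these flows
\[
\Bigl|\,\|\varphi(z)\|-\sqrt{\viol(z)-1}\,\Bigr|\le2\sqrt{10^{-5}}<\tfrac1{100},
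\]
contradicting Theorem~\ref{thm:sos}. Hence $r>10^{-5}\,2^d/|V|$, and $|V|=O(N^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matroid}]
Choose $N$ maximal with $m_N\le m$, so that $N=\Omega(m^{1/34})$. Let $P$ be the base polytope of $[\,I\mid W\,]$. By Proposition~\ref{prop:matroid}, we can apply Proposition~\ref{prop:key} with $p_\ba=\mathbf 1_{J_\ba}$ and $\ell_\bb(y)=\tau_\bb-y(F_\bb)+10^{-5}$. This gives $\sxc(P)\ge2^{\Omega(m^{1/136})}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $N$ maximal such that $m=m_N$ satisfies $m^2+2m\le n$. Then $N=\Omega(n^{1/68})$. Let $T_n$ be the tensor \eqref{eq:tensor} for the columns of $[\,I\mid W\,]$, padded with zeros to shape $n\times n\times n$. It has the stated rank and entries, and it can be written down in polynomial time.

Pad each part of $\iota(y)$ with zeros, and extend each part of $h_F$ by repeating its last entry. The proof of Proposition~\ref{prop:section} is unaffected. Put
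\[
p_\ba=\iota(\mathbf 1_{J_\ba}),\qquad\ell_\bb(p)=Z\,\langle h_{F_\bb},p\rangle+(\tau_\bb-\rk F_\bb)+10^{-5}.
\]
By Propositions~\ref{prop:section} and~\ref{prop:matroid}, we have $p_\ba\in\Delta(T_n)\subseteq K$ and $\ell_\bb(p_\ba)=S(\ba,\bb)+10^{-5}$. Moreover $\ell_\bb\ge10^{-5}$ on $\Delta(T_n)$.

Since $Z\|h_F\|_\infty=O(m^3)=O(n^{3/2})$, moving by $n^{-2}$ in the $\ell_1$-norm changes $\ell_\bb$ by $O(n^{-1/2})$. So $\ell_\bb\ge0$ on $K$ for large $n$. Proposition~\ref{prop:key} now gives $\sxc(K)\ge2^{\Omega(n^{1/272})}$, which exceeds $2^{n^{1/300}}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hives}]
A rational cone is generated by its lattice points. So $L(\mathcal C)$ is the closed cone generated by the triples of positive multiplicity, and $\Delta(T_n)$ is its section on which each of the three parts sums to one. Thus $\Delta(T_n)$ is the projection of a polyhedron with one inequality for each facet of $\mathcal C$, and Theorem~\ref{thm:main} applies.
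\end{proof}

\end{document}
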